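\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem*{defin}{Definition}
\newtheorem{remk}[thm]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Gc}{\mathcal G}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{From a minimization property to smooth integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H$ be a $C^\infty$ Tonelli Hamiltonian whose Ma\~n\'e sets cover the cotangent bundle of a closed connected manifold $M$. We prove that $M$ is diffeomorphic to a torus and that $H$ has $C^\infty$ action-angle coordinates on a dense invariant open set containing all the periodic orbits. When $M$ is a surface, this open set is the whole of $T^*M$: every smooth Tonelli Hamiltonian without conjugate points on $T^*\T^2$ is completely integrable. The two-dimensional argument is local, and applies also to Finsler tori and to twist maps.
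\end{abstract}

\tableofcontents

\section{Introduction}

The dual tiered Ma\~n\'e set $\Nc^T_*(H)$ of a Tonelli Hamiltonian $H:T^*M\to\R$ is the union of its dual Ma\~n\'e sets $\Nc_c^*(H)$, $c\in H^1(M,\R)$. Arnaud \cite{A} showed that $\Nc_*^T(H)=T^*M$ exactly when $H$ is $C^0$-integrable: the Ma\~n\'e sets are then disjoint Lipschitz Lagrangian graphs $\Gc_c$, which we call the \emph{leaves}. She also obtained a dense $G_\delta$ set filled by $C^1$ leaves, and asked whether some leaf can fail to be $C^1$.

Let us recall what has been learned since. Massart and Sorrentino \cite{MS} proved that the torus is the only surface carrying a $C^0$-integrable Hamiltonian. Arcostanzo, Arnaud, Bolle and Zavidovique \cite{AABZ} proved that, on $\T^n$, $C^0$-integrability is equivalent to the absence of conjugate points. They also proved that for smooth $H$ the periodic leaves are smooth and are accumulated by KAM tori. For twist maps, Arnaud and Zavidovique \cite{AZ} obtained $C^1$ leaves and continuous action-angle coordinates, assuming that the foliation is Lipschitz in the transverse direction. In the Riemannian case the metric is flat, by the theorems of Hopf \cite{Ho} and Burago--Ivanov \cite{BI}. Whether a general Tonelli Hamiltonian without conjugate points on a torus is integrable is recorded as open in \cite{ASZ}.

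In this article ``smooth'' means $C^\infty$. We prove:

\begin{thm}\label{T1}
Let $M$ be a closed connected manifold of dimension $n$ and let $H:T^*M\to\R$ be a smooth Tonelli Hamiltonian such that $\Nc_*^T(H)=T^*M$. Then:
\begin{enumerate}
\item $M$ is diffeomorphic to $\T^n$;
\item there are a dense open set $\Omega\subset H^1(M,\R)$, containing the class of every leaf that has a periodic orbit, and a smooth symplectic diffeomorphism
$$\Phi:\T^n\times\Omega\to\bigcup_{c\in\Omega}\Gc_c$$
such that $\Phi(\T^n\times\{c\})=\Gc_c$ and $H\circ\Phi(\theta,c)=\alpha(c)$; on $\Omega$, Mather's function $\alpha$ is smooth with positive definite Hessian;
\item if $n=2$, one can take $\Omega=H^1(M,\R)$.
\end{enumerate}
\end{thm}

So for smooth Hamiltonians on surfaces, the answer to Arnaud's question is negative. All the leaves are smooth, they depend smoothly on $c$, and the flow on each of them is linearizable, whatever the arithmetic of its rotation vector. The third point rests on a local statement.

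\begin{thm}\label{T2}
Let $K$ be a smooth function on an open subset of $T^*\T^2$ such that, on $\{K=0\}$, $K_p\neq0$ and $K_{pp}$ is positive on $\ker K_p$. Let $(\eta_s)$ be a continuous family of closed $1$-forms, indexed by an open interval, with locally bounded Lipschitz constants. Assume that their graphs are pairwise disjoint, contained in $\{K=0\}$ and invariant by the flow of $K$.

Then, after a change of the parameter $s$, the map $(x,s)\mapsto\eta_s(x)$ is smooth, $\partial_s\eta_s$ vanishes nowhere, and $s\mapsto[\eta_s]$ is a regular curve whose curvature vanishes nowhere.
\end{thm}

Here are three consequences.

\begin{cor}\label{C3}
For a smooth Tonelli Hamiltonian on $T^*\T^2$, the following properties are equivalent:
\begin{enumerate}
\item $H$ has no conjugate points;
\item Mather's $\beta$ function is $C^1$;
\item $\beta$ is smooth with positive definite Hessian;
\item $T^*\T^2$ is smoothly foliated by invariant Lagrangian graphs.
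\end{enumerate}
\end{cor}

\begin{cor}\label{C4}
The Heber foliation of a smooth reversible Finsler metric without conjugate points on $\T^2$ is smooth, and the geodesic flow is smoothly conjugate to that of a flat Finsler metric.
\end{cor}

The smoothness of this foliation is a hypothesis in the conjugacy theorem of Nakhl\'e and Sabourau \cite{NS}.

\begin{cor}\label{C5}
Let $f$ be a smooth area-preserving twist diffeomorphism of $\T\times[0,1]$. Every continuous foliation of an open subannulus by $f$-invariant graphs is a smooth foliation.
\end{cor}

For convex billiards, the preprint \cite{O} announces that a continuous invariant foliation of a full neighbourhood of the boundary yields an analytic collar of caustics. We do not use this result.

Our results have two limits. We assume that $H$ is smooth, whereas \cite{A} allows $C^2$ Hamiltonians. Also, we do not settle the following question.

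\begin{ques}
When $n\geq3$, can one always take $\Omega=H^1(M,\R)$?
\end{ques}

Several ideas are borrowed. The averaged metric on a periodic leaf comes from \cite{AABZ}. Near such a leaf we run a Newton scheme in which the resonant terms are controlled by Hopf's integration of the Riccati equation \cite{Ho}. Theorem \ref{T2} starts from the fact that the integral of the product of two closed forms depends only on their classes. This is the mechanism of compensated compactness, and our first cubic estimate is akin to the one known for scalar conservation laws \cite{GP}. We then use Widman's hole-filling device \cite{W}, a positive commutator, and the elliptic argument of \cite{LMM}.

\section{Some background}

A Tonelli Hamiltonian is superlinear in the fibers, with $H_{pp}$ positive definite. We denote by $X_H$ and $(\varphi^H_t)$ the vector field and the flow of a function $H$, and by $\|\cdot\|_l$ the $C^l$ norm. In subsections \ref{s21} to \ref{s23}, $H$ is as in theorem \ref{T1}.

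\subsection{The leaves}\label{s21}

We use the following facts from \cite[Theorem 1, Propositions 11--13 and their proofs]{A}; see also \cite{AABZ} and \cite{F}.
\begin{enumerate}
\item[$\bullet$] The leaf $\Gc_c$ is the graph of a closed form $\eta_c$ of class $c$, and lies in $\{H=\alpha(c)\}$. The function $\alpha$ is convex and superlinear. The Lipschitz constant of $\eta_c$ is locally bounded in $c$, and $(x,c)\mapsto(x,\eta_c(x))$ is a homeomorphism onto $T^*M$. Every invariant Lipschitz Lagrangian graph is a leaf.
\item[$\bullet$] If $z$ and $\varphi_T^H(z)$ lie in the same fiber for some $T>0$, then $\varphi_T^H$ is the identity on the leaf of $z$. Such a leaf is called \emph{periodic}. The classes of the periodic leaves are dense.
\end{enumerate}

\subsection{The Green bundle}\label{s22}

All the orbits are minimizing, so they have no conjugate points. For $t\ne0$, the image of the vertical bundle by $D\varphi_t^H$ is, in canonical coordinates, the graph of a field of symmetric matrices $S_t$. As $t\to+\infty$, $S_t$ converges pointwise to a field $S$. The graph of $S$ is an invariant bundle, the Green bundle, and
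\begin{equation}\label{green}
S_{-t}\le S\le S_t\qquad(t>0);
\end{equation}
see \cite{CI}. Conversely, an orbit that carries an invariant Lagrangian bundle transverse to the vertical has no conjugate points.

\subsection{Regular classes}\label{s23}

\begin{defin}
A class is \emph{regular} if it has a neighbourhood $\mathcal U$ such that $(x,c)\mapsto(x,\eta_c(x))$ is a smooth diffeomorphism from $M\times\mathcal U$ onto an open set. We denote by $\Omega$ the open set of regular classes.
\end{defin}

Suppose that $M=\T^n$. On $\R^n\times\Omega$, put $U(x,c)=\int_0^x\eta_c$ and $\theta=\partial_cU$. Then $\theta-x$ is periodic in $x$, and $\partial_x\theta$ is the transpose of the invertible matrix $P=\partial_c\eta_c$. So $\theta(\cdot,c)$ is a diffeomorphism of $\T^n$, and $U$ generates a symplectic diffeomorphism $\Phi:(\theta,c)\mapsto(x,\eta_c(x))$. Differentiating $H(x,\eta_c(x))=\alpha(c)$ twice gives
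$$D^2\alpha=P^{T}H_{pp}P+H_p\cdot\partial_x(\partial_c^2U).$$
As $\partial_c^2U$ is periodic, the last term has zero mean for any invariant probability measure on the leaf. Hence $D^2\alpha>0$. To prove theorem \ref{T1}, it thus suffices to show that $M$ is a torus and that the relevant classes are regular.

\subsection{Paradifferential calculus}\label{s24}

We recall some results of Bony and Meyer on the real line; see \cite{Bo}, \cite{Me}. Let $\rho>0$ be a non-integer and write $\la\xi\ra=(1+\xi^2)^{1/2}$. A symbol $a(s,\xi)$ has order $m$ and regularity $\rho$ if $\|\partial_\xi^ka(\cdot,\xi)\|_{C^\rho}\le C_k\la\xi\ra^{m-k}$ for all $k$. Its paradifferential operator $T_a$ has order $m$, that is, it maps $H^{t+m}$ to $H^t$ for all $t$.
\begin{enumerate}
\item[$\bullet$] If $b$ has order $m'$ and regularity $\rho$, then up to an operator of order $m+m'-\rho$, $T_aT_b$ has the symbol $\sum_{j<\rho}\partial_\xi^ja\,\partial_s^jb/(i^jj!)$. Up to an operator of order $m-\rho$, $T_a^*$ has the symbol $\sum_{j<\rho}\partial_\xi^j\partial_s^j\bar a/(i^jj!)$. For a smooth symbol, $a(s,D)-T_a$ is smoothing.
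\item[$\bullet$] If $F$ is smooth, $F(0)=0$, $t>0$, and $u$ stays in a bounded subset of $C^\rho$, then $\|F(u)-T_{F'(u)}u\|_{H^{t+\rho}}\le C\|u\|_{H^t}$.
\end{enumerate}
All these bounds are uniform for bounded families of symbols and of functions $F$.

\section{Proof of the first two points of theorem \ref{T1}}

We first prove a perturbative result, and then show that it applies near each periodic leaf.

\subsection{Resonant terms are small}

Let $D(r)=\T^n\times\{|p|\le r\}$. An \emph{invariant slope} for a Hamiltonian on $D(r)$ is a bounded Borel field $S$ of symmetric matrices whose graph is invariant by the linearized flow along every piece of orbit in $D(r)$. We write $f_k(p)$ for the Fourier coefficients of $f(\cdot,p)$, and $\kappa=1/(3n+2)$.

\begin{prop}\label{Phopf}
Let $H=h(p)+f(x,p)$ be smooth on $D(r)$, $r\le2$, and have an invariant slope. Assume that $H_{pp}\geq\lambda>0$, $\lambda\le D^2h\le\lambda^{-1}$ and $\|f\|_2\le\e\le1$. If $k\neq0$, $0<\delta\le1$, $|p_*|\le r-\delta$ and $k\cdot\nabla h(p_*)=0$, then
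$$|f_k(p_*)|\le C(n,\lambda)\,\delta^{-2}\e^{1+\kappa}.$$
\end{prop}

\begin{proof}
Along the orbits, $\dot S+SH_{pp}S+Sf_{px}+f_{xp}S+f_{xx}=0$. The flow preserves the volume, so for every test function $\phi$,
\begin{equation}\label{ric}
\int(\tr S)\,X_H\phi=\int\phi\,\big(\tr(SH_{pp}S)+2\tr(Sf_{px})+\Delta_xf\big).
\end{equation}
Take $\phi=\zeta(p)^2$, where $0\le\zeta\le1$, $\zeta=1$ for $|p|\le r-\delta/2$, and $|\nabla\zeta|\le C/\delta$. The term in $\Delta_xf$ integrates to zero, and $X_H\phi=-2\zeta f_x\cdot\nabla\zeta$. Thus $\lambda\int\zeta^2|S|^2\le C\e\delta^{-1}\int\zeta|S|$, and
\begin{equation}\label{SL2}
\|S\|_{L^2(D(r-\delta/2))}\le C\e/\delta.
\end{equation}

Put $\rho=\e^\kappa$. If $\rho\geq\delta/2$ the result is trivial, so assume $\rho<\delta/2$. Let $e=k/|k|$ and $a=e\cdot\nabla h$. Then $a(p_*)=0$, $\partial_ea\geq\lambda$ and $|\nabla a|\le\lambda^{-1}$. Fix an even cut-off function $\vartheta\geq0$, supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. The function
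$$\vartheta\big(a(p)/\rho^{n+1}\big)\,\vartheta\big(|p-p_*|/\rho\big)$$
has an integral comparable to $\rho^{2n}$, as one sees by integrating first in the direction $e$. Divide it by its integral and call the result $b$. Then $\|b\|_{L^2}\le C\rho^{-n}$ and $\|b\|_1\le C\rho^{-3n-1}$. For $\phi=e^{-2\pi ik\cdot x}b(p)$, (\ref{ric}) and (\ref{SL2}) give
$$\Big|\int bf_k\,dp\Big|\le C\delta^{-2}\big(\rho^{n+1}\rho^{-n}\e+\rho^{-3n-1}\e^2\big)=2C\delta^{-2}\e\rho.$$
The first term comes from $\nabla h\cdot\partial_x\phi$, and the second bounds all the others. Finally, $|f_k-f_k(p_*)|\le C\e\rho$ on the support of $b$.
\end{proof}

\subsection{A Newton scheme}

\begin{prop}\label{Pnewton}
Let $Q$ be a positive definite quadratic form on $\R^n$ and $\Lambda\geq1$. There are an integer $l_0$ and $\e_*>0$ with the following property. Let $\omega\in\R^n$, let $F$ be smooth on $D(2)$ with $\|F-Q\|_{l_0}\le\e_*$, and assume that $H=\omega\cdot p+F$ has an invariant slope bounded by $\Lambda$. Then there is a smooth exact symplectic embedding $\Theta:D(1)\to D(2)$ such that $H\circ\Theta$ depends only on $p$. Moreover $\|\Theta-{\rm id}\|_1\to0$ as $\|F-Q\|_{l_0}\to0$, uniformly in $\omega$.
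\end{prop}

\begin{proof}
Put $d=n+5$ and $\mu=\kappa/(4d)$, and fix $l_0\geq3+6/\mu$. For a small $\e_0$, let $\e_{j+1}=\e_j^{1+\kappa/2}$. Starting from $F_0=F$, we construct Hamiltonians $H_j=\omega\cdot p+F_j$ on $D(1+2^{-j})$. Write $\overline F$ for the mean of $F$ in $x$, and $L_j(l)=1+\|F_j\|_l$. The inductive hypotheses are:
\begin{enumerate}
\item[(a)] $\|F_j-\overline{F_j}\|_0\le\e_j$ and $L_j(l_0)\le\e_j^{-1}$;
\item[(b)] $\|F_j-Q\|_3$ is less than a small constant depending on $Q$, and $H_j$ has an invariant slope bounded by $2\Lambda$.
\end{enumerate}
The notation $A\lesssim B$ means $A\le C^{j+1}B$, where $C$ depends only on $Q$, $\Lambda$ and the orders of the derivatives involved. During step $j$ we shrink the domain a fixed number of times, each time by a fixed fraction of $2^{-j}$. Write $\e=\e_j$ and $N=\e^{-\mu}$.

\emph{Smoothing.} Extend $F_j$ by an extension operator, and convolve with a kernel at scale $1/N$ whose Fourier transform is compactly supported and equal to $1$ near $0$. This gives $F_j=F^\flat+R$, where $F^\flat_k=0$ for $|k|>N$ and
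$$\|F^\flat\|_{l+m}\lesssim N^mL_j(l),\qquad\|R\|_m\lesssim N^{m-l}L_j(l)\quad(\text{the latter for }m\le l).$$
Put $h=\omega\cdot p+\overline{F^\flat}$ and $f=F^\flat-\overline{F^\flat}$. By (a), interpolation and the choice of $l_0$,
$$\|R\|_3\lesssim\e^2,\qquad\|f\|_3\lesssim N\e.$$
In particular $F^\flat$ is $C^3$-close to $Q$. Proposition \ref{Phopf}, applied to $h+(f+R)$, gives $|f_k|\lesssim N^2\e^{1+\kappa}$ on $\{k\cdot\nabla h=0\}$.

\emph{Division.} For $k\ne0$ let $e,a,\vartheta$ be as above, and let $\delta$ be a small multiple of $2^{-j}$. If $|a(p)|\le\delta$, there is a unique $t=t(p)=O(\delta)$ with $a(p-te)=0$. Define $r_k=\vartheta(a/\delta)f_k(p-te)$ and
$$2\pi i|k|\,\chi_k=\frac{f_k-r_k}{a}=\frac{1-\vartheta(a/\delta)}{a}f_k+\vartheta(a/\delta)\frac{\int_0^1\partial_ef_k(p-ute)\,du}{\int_0^1\partial_ea(p-ute)\,du}.$$
The real functions $r$ and $\chi$ with these Fourier coefficients satisfy $X_h\chi=f-r$.

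The last denominator is bounded below. The formulas involve only derivatives of $F^\flat$ of order at most two, and these are bounded in $C^1$. The usual tame estimates for products, compositions and implicit functions therefore give $\|\chi_k\|_l+\|r_k\|_l\lesssim1+\|F^\flat\|_{l+2}$. This is uniform in $\omega$, because $\omega$ only adds a constant to $a$, and $y\mapsto(1-\vartheta(y/\delta))/y$ is bounded on $\R$ together with each of its derivatives. Summing over $|k|\le N$, we get
$$\|\chi\|_{l+1}+\|r\|_l\lesssim N^{n+3}L_j(l),\quad\|\chi\|_0\lesssim N^{n+1}\e,\quad\|r\|_0\lesssim N^{n+2}\e^{1+\kappa}.$$
By interpolation, $\|\chi\|_3\lesssim N^{n+4}\e$.

\emph{The new Hamiltonian.} Let $\Theta_j=\varphi_1^\chi$ and $H_{j+1}=H_j\circ\Theta_j$. Since $X_\chi h=r-f$,
$$F_{j+1}=\overline{F^\flat}+\int_0^1\big(r\circ\varphi_t^\chi+f\circ\varphi_1^\chi-f\circ\varphi^\chi_t\big)\,dt+R\circ\varphi_1^\chi.$$
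Hence, for every $l$,
\begin{equation}\label{step}
\|F_{j+1}-\overline{F^\flat}\|_0\lesssim N^d\e^{1+\kappa},\qquad L_{j+1}(l)\lesssim N^dL_j(l).
\end{equation}
As $N^d=\e^{-\kappa/4}$, (a) holds at step $j+1$ if $\e_0$ is small. Interpolation gives $\|F_{j+1}-F_j\|_3\lesssim N^{d+1}\e$. These quantities, and the $\|\Theta_j-{\rm id}\|_1$, have a sum over $j$ that tends to $0$ with $\e_0$. So (b) persists, the slope being transported by $\Theta_0\circ\dots\circ\Theta_j$.

\emph{Convergence.} By (\ref{step}), $\e_{j+1}L_{j+1}(l)\lesssim\e_j^{\kappa/4}\,\e_jL_j(l)$. Thus $\e_jL_j(l)$ is bounded in $j$ for every $l$. Interpolating with a large $l$, we see that $\|\Theta_j-{\rm id}\|_m=O(\e_j^{1/2})$ for every $m$. So $\Theta_0\circ\dots\circ\Theta_j$ converges in $C^\infty(D(1))$, and its limit has the required properties by (a).
\end{proof}

\subsection{Periodic leaves}

We return to the hypotheses of theorem \ref{T1}. Let $\Gc_c$ be a leaf on which $\varphi_T^H$ is the identity. Then $\eta_c(x)$ is a continuous solution $p$ of the equation ``$\varphi^H_T(x,p)$ lies above $x$''. There are no conjugate points, so $\eta_c$ is smooth by the implicit function theorem. After a translation by $\eta_c$ in the fibers,
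$$H=\alpha(c)+H_1+H_2+O(|p|^3),$$
where $H_1=p(V(x))$ for some vector field $V$, and $H_2$ is a positive definite quadratic form in $p$. The flow $(\psi_t)$ of $H_1$ is the cotangent lift of the flow of $V$, so it is $T$-periodic. Put
$$Q=\frac1T\int_0^TH_2\circ\psi_t\,dt,\qquad W=\frac1T\int_0^Tt\,(H_2-Q)\circ\psi_t\,dt.$$
Then $Q$ is the Hamiltonian of a Riemannian metric for which $V$ is a Killing field, and $X_{H_1}W=H_2-Q$. Let $m_\e(x,p)=(x,\e p)$ and $\Psi_\e=\varphi_1^W\circ m_\e=m_\e\circ\varphi_\e^W$. We obtain
\begin{equation}\label{nf}
H^\e:=\e^{-2}\big(H\circ\Psi_\e-\alpha(c)\big)=\e^{-1}H_1+Q+\e R_\e,
\end{equation}
where $R_\e$ is bounded in $C^\infty$ on compact sets as $\e\to0$. The flow of $H^\e$ at time $t$ is $\Psi_\e^{-1}\circ\varphi^H_{t/\e}\circ\Psi_\e$.

\begin{prop}\label{Pper}
On each compact set, the pull-back of the Green bundle by $\Psi_\e$ is transverse to the vertical, uniformly as $\e\to0$. The metric $Q$ has no conjugate points.
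\end{prop}

\begin{proof}
The isotopy $\psi_{-t/\e}\circ\varphi_t^{H^\e}$ is generated by $Q+\e R_\e\circ\psi_{t/\e}$, and $\varphi^W_\e\to{\rm id}$. So if $t_\e\in\e T\Z$ and $t_\e\to t$, then
\begin{equation}\label{conv}
m_\e^{-1}\circ\varphi^H_{t_\e/\e}\circ m_\e\to\varphi_t^Q\quad\text{in }C^1\text{ on compact sets}.
\end{equation}
On a given compact set, the images of the vertical by $D\varphi^Q_{\pm t}$ are transverse to the vertical for small $t>0$. By (\ref{green}) and (\ref{conv}), the pull-back $G^\e$ of the Green bundle by $m_\e$ has a uniformly bounded slope there. This gives the first claim.

Given $z$, let $L$ be a limit point of $G^\e(z)$. By (\ref{conv}) and the same bound, $D\varphi_t^Q(L)$ is transverse to the vertical for all $t$. This gives the second claim.
\end{proof}

Let us show that $\pi_1(M,x)$ is abelian. By Tonelli's theorem, any of its elements is represented by an extremal loop $a:[0,1]\to M$. By subsection \ref{s21}, $a$ is the projection of an orbit of a leaf on which $\varphi^H_1$ is the identity. The flow of this leaf projects to a flow $(f_t)$ on $M$ with $f_1={\rm id}$. For any loop $b$ at $x$, the map $(t,u)\mapsto f_t(b(u))$ is defined on $\T^2$, so the classes of $a$ and $b$ commute.

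Lebedeva \cite{L}, extending \cite{BI}, proved that a closed Riemannian manifold without conjugate points whose fundamental group has polynomial growth has a flat torus as a finite Riemannian cover. So, for every periodic leaf, $Q$ is flat. By Bieberbach's theorem, a closed flat manifold with abelian fundamental group is a flat torus. This proves the first point of theorem \ref{T1}.

The Killing fields of a flat torus are constant. Thus we can identify $M$ with $\T^n$ in such a way that $Q=Q(p)$ and $\e^{-1}H_1=\omega_\e\cdot p$. By (\ref{nf}) and proposition \ref{Pper}, proposition \ref{Pnewton} applies to $H^\e$ for small $\e$. The map $\varphi_\e^W\circ\Theta$ is exact symplectic and $C^1$-close to the identity. Hence the invariant Lagrangian tori $\Psi_\e\circ\Theta(\T^n\times\{I\})$, $|I|<1$, are graphs, and they smoothly foliate an open set. After translating back, they are the leaves $\Gc_{c+\e I}$. So $c$ is regular, and the second point follows from subsections \ref{s21} and \ref{s23}.

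\section{Proof of theorem \ref{T2}}

We write $\E$ for the integral over $x\in\T^2$. Any two continuous closed forms satisfy
\begin{equation}\label{null}
\E\det(\zeta_1,\zeta_2)=\det([\zeta_1],[\zeta_2]).
\end{equation}
It is enough to work on a small interval $J$ of parameters around a given one: at the end, the arclength of $[\eta_s]$ provides a global smooth parameter.

\subsection{An identity between areas}

Choose a smooth section of $\{K=0\}$ close to the given graph. Starting from this section, parametrize each fiber of $\{K=0\}$ by affine arclength. This gives short arcs $\gamma_x$, smooth in all the variables, with $\det(\gamma_x',\gamma_x'')=1$. Then $\det(\gamma_x',\gamma_x''')=0$, so
\begin{equation}\label{aff}
\det(\gamma_x'(u),\gamma_x'(v))=v-u+O(|v-u|^3).
\end{equation}
For $s\in J$ we have $\eta_s(x)=\gamma_x(\sigma(x,s))$. The function $\sigma$ is continuous and uniformly Lipschitz in $x$. After possibly reversing $s$, it is strictly increasing in $s$. We often omit $x$. By shrinking $J$ we can make $\delta=\sup_x{\rm osc}_J\,\sigma(x,\cdot)$ as small as we like.

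Let $\Gamma(s)=[\eta_s]$. By (\ref{null}), the oriented area of the triangle $\Gamma(s_1)\Gamma(s_2)\Gamma(s_3)$ is the mean of the areas of the corresponding triangles in the fibers. It is therefore positive when $s_1<s_2<s_3$. Fix such a triple, $s_2$ being the given parameter. For $a<b$ near $s_2$, the vector $\Gamma(b)-\Gamma(a)$ is then a positive combination of $\Gamma(a)-\Gamma(s_1)$ and $\Gamma(s_3)-\Gamma(b)$, which are close to two fixed independent vectors. So some linear form increases strictly along $\Gamma$ near $s_2$. We take it as the new parameter. In unimodular linear coordinates we now have
$$\Gamma(s)=(s,A(s)),$$
with $A$ convex. Shrinking $J$, we may assume that the measure $A''$ is finite.

Approximate the region between an arc and its chord by inscribed polygons. We find that the area of this region for $\Gamma$ is also the mean of the corresponding areas in the fibers. By (\ref{aff}), an arc of affine length $\ell$ cuts off the area $\ell^3/12+O(\ell^5)$. Thus, for $a<b$,
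\begin{equation}\label{cap}
\E(\sigma(b)-\sigma(a))^3=6\int_a^b(y-a)(b-y)\,A''(dy)+O\big(\E(\sigma(b)-\sigma(a))^5\big).
\end{equation}
The last constant depends only on $\gamma$. For small $\delta$, the error is at most half of the left side.

Put $g_h(s)=(\sigma(s+h)-\sigma(s))/h$. Integrating (\ref{cap}) shows that $\E\int g_h^3\,ds$ is bounded as $h\to0$. So $g=\partial_s\sigma\geq0$ belongs to $L^3(\T^2\times J)$, and $g_h\to g$ in $L^3_{loc}$. Since $hg_h\to0$ uniformly, (\ref{cap}) also gives
\begin{equation}\label{A2}
A''=\E g^3.
\end{equation}
A nonnegative Lipschitz function on $\T^2$ exceeds half of its maximum on a disc whose radius is proportional to this maximum. The left side of (\ref{cap}) being $O((b-a)^2)$, we deduce
\begin{equation}\label{hold}
\max_x\,(\sigma(x,b)-\sigma(x,a))\le C(b-a)^{2/5}.
\end{equation}

\subsection{An energy inequality}

\begin{prop}\label{Pen}
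Let $w=g^{3/2}$. Then $\partial_sw\in L^2_{loc}(\T^2\times J)$, and $\E\sup_Ig^4<\infty$ for every compact interval $I\subset J$. The measure $d\nu=\E(\partial_sw)^2\,ds$ satisfies, for every test function $\phi\geq0$ on $J$,
\begin{equation}\label{energy}
\int\phi\,d\nu\le\frac3{10}\,\E\int\phi''g^3\,ds+C\,\E\int\phi\,g^5\,ds.
\end{equation}
\end{prop}

\begin{proof}
Let $u=g_h(s-h)$ and $v=g_h(s)$. Apply (\ref{cap}) to $[s-h,s]$, $[s,s+h]$ and $[s-h,s+h]$, and use
$$\tfrac12(u^3+v^3)-\big(\tfrac{u+v}2\big)^3=\tfrac38(u+v)(u-v)^2.$$
With $q=h^{-2}(u+v)(u-v)^2$, we obtain
\begin{equation}\label{def}
\tfrac38\,\E q=h^{-2}\int_{-1}^1k(z)A''(s+hz)\,dz+O\big(\E(u^5+v^5)\big),
\end{equation}
where $k(z)=3|z|(1-|z|)-\frac34(1-z^2)$. The moments of $k$ of orders $0,1,2$ are $0,0,\frac1{10}$. So the integral against $\phi$ of the first term on the right is bounded by $C\|\phi''\|_0\int A''$, and it tends to $\frac1{20}\int\phi''A''$.

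Let us absorb the error when $\phi=\chi^2$, with $\chi\geq0$ a test function. In the next sums, $s$ runs over the points of a coset of $h\Z$ that are within $h$ of the support of $\chi$. We have $h\sum(u+v)\le2\delta$. Summing the increments of $\chi v^2$ and using the Cauchy--Schwarz inequality, we get on this coset
\begin{align*}
\max\chi\,(u^2+v^2)&\le C\sum\chi\,|v^2-u^2|+C\|\chi'\|_0\,h\sum u^2\\
&\le C\delta^{1/2}\Big(h\sum\chi^2q+\|\chi'\|_0^2\,h\sum u^3\Big)^{1/2},
\end{align*}
with absolute constants. Square this, multiply by $h\sum(u+v)$, and average over the cosets and over $x$:
\begin{equation}\label{five}
\E\int\chi^2(u^5+v^5)\le C\delta^2\Big(\E\int\chi^2q+\|\chi'\|_0^2\,\E\int g_h^3\Big).
\end{equation}
If $\delta$ is small enough, depending only on $\gamma$, then (\ref{def}) and (\ref{five}) bound both $\E\int\chi^2q$ and $\E\int\chi^2v^5$ independently of $h$. In particular $g\in L^5_{loc}$, and $g_h\to g$ in $L^5_{loc}$.

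Now $h^{-2}(v^{3/2}-u^{3/2})^2\le\frac94q$, and $h^{-1}(v^{3/2}-u^{3/2})\to\partial_sw$ as distributions. So $\partial_sw\in L^2_{loc}$, and (\ref{energy}) follows from (\ref{def}) by lower semicontinuity. Finally, $\partial_s(g^2)=\frac43g^{1/2}\partial_sw$ gives $\sup_Ig^4\le C_I\,\delta\int_I\big(g^3+(\partial_sw)^2\big)$.
\end{proof}

\begin{prop}\label{Phole}
On each compact subinterval of $J$ there are $\tau\in(0,1)$ and $C$ such that $\nu([s-r,s+r])\le Cr^{4\tau}$ for all small $r$.
\end{prop}

\begin{proof}
Translate $s$ to $0$. Let $I=[-2r,2r]$, $I_-=[-2r,-r]$ and $I_+=[r,2r]$. For almost every $x$, the function $g(x,\cdot)$ is continuous. Let $m,m_\pm$ be its maxima and $o,o_\pm$ its oscillations on $I,I_\pm$. Since ${\rm osc}_I\,w\geq m^{1/2}o$, we have
\begin{equation}\label{osc}
mo^2\le4r\int_I(\partial_sw)^2,\qquad m_\pm o_\pm^2\le r\int_{I_\pm}(\partial_sw)^2.
\end{equation}
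Take smooth probability densities $\rho_\pm$ supported in $I_\pm$, with $|\rho'_\pm|\le Cr^{-2}$. Let $\phi$ be the test function such that $\phi'=\rho_--\rho_+$; it equals $1$ on $[-r,r]$. Put $d_\pm=-\int\rho_\pm'g=O(o_\pm/r)$. Expanding $g^3$ around $m_\pm$, we get
\begin{equation}\label{h1}
\int\phi''g^3=3m_+^2d_+-3m_-^2d_-+O\big(m(o_+^2+o_-^2)/r\big).
\end{equation}
We compare this with
$$B=\iint\rho_-'(a)\rho_+'(b)\,g(a)g(b)\,(\sigma(b)-\sigma(a))\,da\,db.$$
Split $\sigma(b)-\sigma(a)$ at the points $\pm r$, and note that
\begin{align*}
\int\rho_+'(b)g(b)(\sigma(b)-\sigma(r))\,db&=-m_+^2+O(m_+o_+),\\
\int\rho_-'(a)g(a)(\sigma(-r)-\sigma(a))\,da&=m_-^2+O(m_-o_-).
\end{align*}
This gives $B=m_+^2d_--m_-^2d_++O(mo_+o_-/r)$. The main terms of (\ref{h1}) and of $3B$ add up to $3(m_+^2-m_-^2)(d_++d_-)$. Hence
\begin{equation}\label{h2}
\Big|\int\phi''g^3+3B\Big|\le C\,mo\,(o_++o_-)/r.
\end{equation}

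The two forms $\int\rho_\pm'\,g\,\gamma'(\sigma)\,ds=-\int\rho_\pm''\,\eta_s\,ds$ are closed, and their classes both lie on the second coordinate axis. By (\ref{null}), (\ref{aff}) and H\"older's inequality,
$$|\E B|\le Cr^{-4}\,\E\Big(\int_Ig\Big)^5\le C\,\E\int_Ig^5.$$
Moreover $\E\int_Ig^5\le Cr^{2/5}$, by (\ref{hold}) and the bound on $\E\sup g^4$.

For any $\e>0$ we have $mo\,o_\pm\le\e mo^2+C_\e m_\pm o_\pm^2$. This is clear if $o_\pm\le\e o$. Otherwise $o<o_\pm/\e$, and $m\le m_\pm+o\le(1+1/\e)m_\pm$. With a small $\e$, (\ref{energy}), (\ref{osc}) and (\ref{h2}) now give
$$\nu([-r,r])\le C_1\nu(I_-\cup I_+)+Cr^{2/5}.$$
Adding $C_1\nu([-r,r])$ to both sides, we get $\nu([-r,r])\le\frac{C_1}{1+C_1}\nu([-2r,2r])+Cr^{2/5}$. The result follows by iteration.
\end{proof}

\subsection{Bounds that are uniform in $x$}

We now use the dynamics. Let $V(x)=K_p(x,\eta_s(x))$. It is a nowhere vanishing Lipschitz vector field, whose orbits are the projections of the orbits in the graph of $\eta_s$.

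\begin{prop}\label{PC1}
Locally in $s$, the functions $\sigma(x,\cdot)$ are bounded in $C^{1+\tau}$ uniformly in $x$. The function $g$ is continuous and positive.
\end{prop}

\begin{proof}
Fix $s$ and a small $r>0$, and let $G_\pm(x)=|\sigma(x,s\pm r)-\sigma(x,s)|$. If $x(t)$ is the orbit of $V$ through $x$, then
\begin{equation}\label{gap}
|G_\pm(x(t))-G_\pm(x)|\le C|t|\,G_\pm(x)\qquad(|t|\le1).
\end{equation}
Indeed, in the coordinates $(x,\sigma)$, consider the two orbits that start above $x$ on the graphs of $\eta_s$ and $\eta_{s\pm r}$. By Gronwall's lemma, their difference at time $t$ is $(0,\pm G_\pm(x))+O(|t|G_\pm(x))$. The second graph being Lipschitz, (\ref{gap}) follows.

Let $G=G_++G_-$ and $D=G_+-G_-$. In the notation of the previous proof, $G\le2rm$ and $|D|\le ro$. So (\ref{osc}) and proposition \ref{Phole} give $\E(GD^2)\le Cr^{4+4\tau}$.

Fix $x$ and a small constant $c_1>0$. Consider the points $y$ within distance $c_1|D(x)|$ of the arc $\{x(t):|t|\le c_1|D(x)|/G(x)\}$. They form a set whose area is at least a constant times $D(x)^2/G(x)$. By (\ref{gap}) and the Lipschitz bound, they satisfy $|G_\pm(y)-G_\pm(x)|\le|D(x)|/4$. Hence $|D(y)|\geq|D(x)|/2$ and $G(y)\geq G(x)/2$. It follows that $D(x)^4\le C\,\E(GD^2)$, that is,
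$$|\sigma(x,s+r)-2\sigma(x,s)+\sigma(x,s-r)|\le Cr^{1+\tau}.$$
This is the characterization of $C^{1+\tau}$ by second differences. In particular $g_h\to g$ locally uniformly, so $g$ is continuous.

As $\Gamma'=\E(g\gamma'(\sigma))\neq0$, the function $g(\cdot,s)$ is not identically zero. By (\ref{A2}), $A$ is $C^2$ and $A''>0$. Suppose that $Z=\{x:g(x,s)=0\}$ is not empty. It is compact, and invariant by (\ref{gap}). So it carries a $V$-invariant probability measure $\mu$. Let $\varrho=\int V\,d\mu$. Since $\int du(V)\,d\mu=0$ for every $C^1$ function $u$,
$$\la\Gamma(s)-\Gamma(s'),\varrho\ra=\int(\eta_s-\eta_{s'})(V)\,d\mu.$$
By the hypothesis on $K_{pp}$, the integrand is comparable to $(\sigma(s')-\sigma(s))^2$. So the left side is positive for $s'\ne s$, and it is $o((s'-s)^2)$. Thus $\varrho\ne0$ is annihilated by $\Gamma'(s)$ and $\Gamma''(s)$. These are independent, a contradiction.
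\end{proof}

\subsection{Higher regularity}

\begin{prop}\label{Pinf}
Locally in $s$, each derivative $\partial_s^k\sigma$ exists and is bounded uniformly in $x$.
\end{prop}

\begin{proof}
Shrink $J$ so that the bounds of proposition \ref{PC1} hold on $J$. The arcs being short, we can write
$$\eta_s(x)=\gamma_x(0)+y\,\gamma_x'(0)+F_x(y)\,\gamma_x''(0),$$
where $F_x$ is smooth, $F_x(0)=0$ and $F_x''>0$. The function $y=y(x,s)$ differs from $\sigma$ by a smooth change of coordinate. So it is uniformly $C^{1+\tau}$ in $s$, with $\partial_sy$ bounded below. We claim that if $y\in L^2(\T^2;H^t_{loc}(J))$ for some $t\geq1$, then the same holds for $t+\tau/2$. The hypothesis is true for $t=1$.

Take test functions $\chi$ and $0\le\chi_1\le1$ on $J$, with $\chi_1=1$ near the support of $\chi$. Put $u=\chi_1y$ and $v=F_x'(u)$. For $0<\e\le1$, let
$$b(\xi)=\xi^5\la\xi\ra^{2t+\tau-4}\la\e\xi\ra^{-1-\tau},\qquad P=\partial_s^2\circ\chi\circ(ib/\xi^4)(D)\circ\chi\circ\partial_s^2.$$
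The operator $P$ is real and skew-adjoint, with principal symbol $i\chi^2b$. It has order $2t$ for fixed $\e$, and order $2t+1+\tau$ uniformly in $\e$. We have
\begin{equation}\label{skew}
\E\la Pu,F_x(u)\ra_{L^2(\R)}=0.
\end{equation}
Indeed, for every test function $\phi$, the class of $\int\phi''\eta_s\,ds$ lies on the second axis. So (\ref{null}) says that the distribution $\partial_s^2\partial_{s'}^2\E[y(s)F_x(y(s'))]$ is symmetric in $(s,s')$. This gives (\ref{skew}) when $b$ is truncated by an even cut-off function. The truncation is removed by dominated convergence, because $u$ and $F_x(u)$ belong to $L^2(\T^2;H^t)$.

We now apply subsection \ref{s24} for each $x$, with constants independent of $x$ and $\e$. The remainder $F_x(u)-T_vu$ is bounded in $H^{t+1+\tau}$ by $C\|u\|_{H^t}$. Therefore
$$2\la Pu,F_x(u)\ra=\la(T_v^*P-PT_v)u,u\ra+O(\|u\|^2_{H^t}).$$
The symbol $v$ is real, independent of $\xi$, and has regularity $1+\tau$. So, up to an operator of order $2t$, $T_v^*P-PT_v$ has the symbol $-\chi^2(\partial_sv)\,b'$.

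This symbol has a sign. First, $\partial_sv=F_x''(y)\partial_sy$ is bounded below near the support of $\chi$. Second,
$$\xi b'/b\geq\min(5,2t+\tau+1)-1-\tau\geq2.$$
Hence $\lambda=(1+b')^{1/2}$ is a symbol of order $t+\tau/2$ uniformly in $\e$, and $a=\chi(\partial_sv)^{1/2}\lambda$ has this order and regularity $\tau$. Up to an operator of order $2t$, $T_a^*T_a$ has the symbol $\chi^2(\partial_sv)b'$. So (\ref{skew}) gives
$$\E\|T_au\|_{L^2}^2\le C\,\E\|u\|^2_{H^t}.$$
Let $a_1(s)$ be a $C^\tau$ function equal to $(\partial_sv)^{-1/2}$ on the support of $\chi$. Then $T_{a_1}T_a-\chi\lambda(D)$ has order at most $t$. Thus $\E\|\chi\lambda(D)u\|_{L^2}^2\le C\,\E\|u\|_{H^t}^2$. As $\e\to0$, $\lambda$ tends to an elliptic symbol of order $t+\tau/2$, and the claim follows.

So $\chi y\in L^2(\T^2;H^t)$ for all $t$. Let $q_j(x)$ be the sup norm of the $j$-th Littlewood--Paley block of $\chi y(x,\cdot)$. Then $\E q_j^2=O(2^{-jN})$ for every $N$. The $q_j$ are uniformly bounded and uniformly Lipschitz in $x$, so $\max q_j^4\le C\,\E q_j^2$. This proves the proposition.
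\end{proof}

Let us finish the proof of theorem \ref{T2}. On the open subset of $\{K=0\}$ filled by the graphs, consider $s$ as a function of $(x,\sigma)$. It is continuous and invariant by the flow. Let $Y=\partial_\sigma$ and $Y_t=(\varphi^K_t)_*Y$. By propositions \ref{PC1} and \ref{Pinf}, all the $Y^ks$ are locally bounded. By invariance, so are the $Y_t^ks$, and $X_Ks=0$.

The fields $X_K$ and $[Y,X_K]$ project to $K_p$ and $K_{pp}\gamma'$. These vectors are independent, because the covector $\gamma'$ annihilates the first and not the second. So near any point, $X_K,Y,Y_t$ form a frame for small $t\ne0$. The operator $X_K^{2k}+Y^{2k}+Y_t^{2k}$ is then elliptic with smooth coefficients, and it sends $s$ to a locally bounded function. Hence $s\in H^{2k}_{loc}$ for every $k$, and $s$ is smooth. Since $Ys=1/g\neq0$, the function $\sigma$ is smooth too. The other assertions are the inequalities $g>0$ and $A''>0$. \qed

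\begin{remk}\label{Runif}
Suppose that $K$ depends smoothly on a parameter, and that the family $(\eta_s)$ depends continuously on it, with locally bounded Lipschitz constants. For nearby values of the parameter we can use the same linear coordinates and the same $J$, and $\gamma$ depends smoothly on the parameter. The constants, up to the $C^{1+\tau}$ bound, depend only on $K$, $\gamma$, the Lipschitz constants, the intervals and $\int_JA''$. So they are locally uniform. Then $g$ is jointly continuous with respect to the parameter too, hence locally bounded below. The constants in proposition \ref{Pinf} and in the elliptic estimate are therefore locally uniform. So all the $C^l$ norms of $\sigma$ are locally bounded.
\end{remk}

\section{Proof of the third point of theorem \ref{T1}}

Here $M=\T^2$. Let $\Gc_{c_0}$ be the leaf through a minimum point of $H$. It consists of minimum points, so it is periodic and $c_0$ is regular. By strict convexity, $H_p\neq0$ and $H>\min H$ outside this leaf.

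For $E>\min H$ and $s\in\R/2\pi\Z$, the ray from $c_0$ directed by $e(s)=(\cos s,\sin s)$ meets $\{\alpha=E\}$ at a single point $c(E,s)$. Write
$$\eta^E(x,s)=\eta_{c(E,s)}(x),\qquad V^E=H_p(x,\eta^E).$$
Apply theorem \ref{T2} to $K=H-E$. The convex curve $\{\alpha=E\}$ is smooth with nonvanishing curvature. It is transverse to the rays, so $s$ is a smooth parameter. By remark \ref{Runif}, $E\mapsto\eta^E$ is locally bounded in every $C^l$, and hence continuous in every $C^l$. It remains to differentiate with respect to $E$.

Let $\mathcal Z$ be the space of smooth families $\zeta=(\zeta_s)$ of closed forms such that $[\zeta_s]\in\R e(s)$.

\begin{prop}\label{Pcoh}
For $\zeta\in\mathcal Z$ we have $\|\zeta\|_l\le C_l\|\zeta(V^E)\|_{l+4}$, locally uniformly in $E$. The norms are taken in the variables $(x,s)$.
\end{prop}

\begin{proof}
The closed form $\partial_s\eta^E$ vanishes nowhere and annihilates $V^E$. The closed form $\eta^E-\eta_{c_0}$ is positive on $V^E$, by convexity. These two forms are thus independent at each point, and so are their classes, by (\ref{null}). Take the combinations of them, with coefficients depending only on $s$, whose classes are $[dx_1]$ and $[dx_2]$. Their primitives vanishing at $0$ define a diffeomorphism $x\mapsto\theta$ of $\T^2$. It is smooth in $s$, and it is bounded in every $C^l$, together with its inverse, locally uniformly in $E$.

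In the coordinates $\theta$ both forms are constant. So $V^E$ is the product of a positive function and of the outer unit normal $N(s)$ to the curve $\{\alpha=E\}$. Write $\zeta=a(s)e(s)+d_\theta v$, with $v$ of zero mean, and let $f=\zeta(N)$. The Fourier coefficients in $\theta$ satisfy
$$f_0=a\,(e\cdot N),\qquad f_k=2\pi i\,(k\cdot N(s))\,v_k\quad(k\ne0).$$
We have $e\cdot N>0$. As $s\mapsto N(s)$ is a diffeomorphism of the circle, the zeros of $k\cdot N/|k|$ are simple, uniformly in $k$. Hadamard's lemma gives $\|v_k\|_m\le C_m|k|^{-1}\|f_k\|_{m+1}$. We conclude by summing over $k$.
\end{proof}

Let $\zeta=\eta^{E'}-\eta^E\in\mathcal Z$. By Taylor's formula and the tame estimate for products,
$$\|\zeta(V^E)-(E'-E)\|_{l+4}\le C_l\|\zeta\|_0\|\zeta\|_{l+4}.$$
Since $\|\zeta\|_{l+4}\to0$ as $E'\to E$, proposition \ref{Pcoh} gives $\|\zeta\|_l=O(|E'-E|)$ for all $l$. Consequently $\zeta(V^E)/(E'-E)\to1$ in $C^\infty$. By proposition \ref{Pcoh} again, the quotients $\zeta/(E'-E)$ satisfy the Cauchy criterion in $C^\infty$. So $E\mapsto\eta^E$ is differentiable with values in $C^\infty$.

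Suppose that it is $m\geq1$ times differentiable, and let $\zeta^E=\partial_E^m\eta^E\in\mathcal Z$. Differentiating $H(x,\eta^E)=E$ gives $\zeta^E(V^E)=R^E$, where $R^E$ involves only derivatives of lower order and is therefore differentiable in $E$. By proposition \ref{Pcoh}, $\zeta^E$ is locally bounded in $C^\infty$. Moreover
$$(\zeta^{E'}-\zeta^E)(V^E)=R^{E'}-R^E-\zeta^{E'}(V^{E'}-V^E).$$
The same proposition shows first that $\zeta^E$ is continuous, and then that it is differentiable. By induction, $\eta^E(x,s)$ is smooth in $(x,E,s)$.

Finally, $\partial_E\eta(V^E)=1$, whereas $\partial_s\eta\neq0$ annihilates $V^E$. So $\det(\partial_E\eta,\partial_s\eta)$ never vanishes, and by (\ref{null}) neither does $\det(\partial_Ec,\partial_sc)$. Every class $c\neq c_0$ is thus regular, and theorem \ref{T1} is proved. \qed

\section{Proof of the corollaries}

\subsection{Proof of corollary \ref{C3}}

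Property 1 is equivalent to $C^0$-integrability by \cite[Theorem 1]{AABZ}. So is property 2, by \cite{MS}. By \cite{A}, $C^0$-integrability implies $\Nc_*^T(H)=T^*\T^2$. Theorem \ref{T1} then gives property 4, and also property 3, because $\beta$ is the Legendre transform of $\alpha$. Conversely, 3 implies 2, and 4 implies $C^0$-integrability.

\subsection{Proof of corollary \ref{C4}}

The Heber foliation is a continuous foliation of the unit cotangent bundle by invariant graphs of closed forms $\eta_s$, $s\in\T$; see \cite{NS}. These forms are uniformly Lipschitz, as continuous solutions of one convex Hamilton--Jacobi equation \cite{F}. By theorem \ref{T2}, the foliation is smooth.

With a suitable orientation $\det(\eta_s,\partial_s\eta_s)>0$, so $\Gamma=[\eta_s]$ satisfies $\det(\Gamma,\Gamma')>0$ by (\ref{null}). Disjoint graphs have distinct classes, because an exact form has a zero. Thus $\Gamma$ is a simple closed curve around $0$ with nonvanishing curvature, that is, the unit circle of a Minkowski norm $F_0^*$.

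To the class $c=t\Gamma(s)$, $t>0$, associate the form $t\eta_s$. The construction of subsection \ref{s23} gives a homogeneous symplectic diffeomorphism of $\T^2\times(\R^2\setminus\{0\})$ that pulls the dual Finsler norm back to $F_0^*(c)$. This is the required conjugacy.

\subsection{Proof of corollary \ref{C5}}

We may assume that the twist is positive. By Moser's theorem \cite{Mo}, $f$ is the time-one map of a smooth Hamiltonian $h(x,t,p)$, $1$-periodic in $t$, with $h_{pp}>0$. The image at time $t$ of an invariant graph is an essential curve. It is invariant by the map from time $t$ to time $t+1$, which is a composition of positive twist maps. By Birkhoff's theorem \cite[Chapter I]{He}, this curve is a graph $p=P_s(x,t)$. The twist condition over short positive and negative times bounds its Lipschitz constant uniformly.

By invariance, the forms $P_s\,dx-h(x,t,P_s)\,dt$ on $\T^2$ are uniformly Lipschitz and closed. Theorem \ref{T2} applies to them, with $K=p_t+h(x,t,p)$. After a change of parameter, $P_s(x,0)$ is therefore smooth in $(x,s)$, with $\partial_sP_s\neq0$.

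\end{document}
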